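\documentclass[11pt]{amsart}
\usepackage{amsmath, amsthm, amsfonts, amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\theoremstyle{definition}
\newtheorem{exam}[theo]{Example}
\newtheorem{df}[theo]{Definition}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\BB}{\mathbf{B}}
\newcommand{\MM}{\mathbf{M}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\sN}{s\mathcal{N}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\rig}{\mathrm{rig}}

\begin{document}

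\title[Solid cores of free Araki-Woods factors]{A characterization of solidity for the continuous cores of free Araki-Woods factors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the continuous core of a free Araki-Woods factor $\Gamma(H_\R,U_t)''$ is solid if and only if $(U_t)$ is the direct sum of a mildly mixing representation and a representation of dimension at most one. In that case the core is also $\omega$-solid and stably strongly solid. The same characterization holds for the $q$-Araki-Woods factors, for all $-1<q<1$, and for Bogoljubov crossed products by countably infinite abelian groups. For the group $\Z$ and $q=0$, it was conjectured by Raum. As an application, the Cantor measure gives a strongly solid ${\rm II_1}$ factor with full fundamental group which embeds neither into a free group factor nor into a finite corner of the core of any mixing free Araki-Woods factor.
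\end{abstract}

\subjclass[2020]{46L10; 46L54; 37A25}
\keywords{Free Araki-Woods factors; (Strongly) solid factors; Mild mixing; Deformation/rigidity; Intertwining techniques}

\maketitle

\section{Introduction and statement of the main results}

Let $(U_t)$ be an orthogonal representation of $\R$ on a separable real Hilbert space $H_\R$. Shlyakhtenko \cite{Sh97} associated with it the {\it free Araki-Woods} algebra $\Gamma(H_\R,U_t)''$, which is a factor of type ${\rm III_1}$ unless $(U_t)$ is trivial or periodic. It is the member $q=0$ of Hiai's family $\Gamma_q(H_\R,U_t)''$, $-1<q<1$ \cite{Hi03}. This paper determines which of these algebras have a solid {\it continuous core} $M=\Gamma_q(H_\R,U_t)''\rtimes_\sigma\R$.

Fix a free ultrafilter $\omega$ on $\N$. Following \cite{Oz04, OP10, HRa15, BHV18}, a finite von Neumann algebra $N$ is called:
\begin{itemize}
\item {\it solid} (resp. {\it semisolid}) if $A'\cap N$ is amenable whenever $A\subset N$ is diffuse (resp. of type ${\rm II_1}$);
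\item {\it $\omega$-solid} if $Q\subset N$ is amenable whenever $Q'\cap N^\omega$ is diffuse;
\item {\it strongly solid} if the normalizer of every diffuse amenable $A\subset N$ generates an amenable algebra;
\item {\it stably strongly solid} if the same is true of the stable normalizer
$$\sN_N(A)=\{x\in N : xAx^*\subset A,\ x^*Ax\subset A\}.$$
\end{itemize}
A semifinite algebra $(M,\Tr)$ is said to have one of these properties if $pMp$ has it for every non-zero projection $p$ of finite trace.

Houdayer \cite[Theorem 1.1]{Ho10} proved that the core of a type ${\rm III_1}$ free Araki-Woods factor is always semisolid, and that it is solid when $(U_t)$ is mixing. When $(U_t)$ is the sum of a mixing representation and a representation of dimension at most one, the core was later shown to be strongly solid by Houdayer \& Ricard \cite[Theorem D]{HRi11} and $\omega$-solid by Houdayer \& Raum \cite[Theorem B]{HRa15}. To our knowledge, no weaker hypothesis was known to imply solidity. Some hypothesis is needed, although the type ${\rm III}$ factors themselves are always strongly solid: see Boutonnet, Houdayer \& Vaes \cite{BHV18} for $q=0$ and Isono \cite{Is26} for all $q$.

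\begin{df}
Let $\pi$ be an orthogonal or unitary representation of a non-compact locally compact group $G$. A subspace $K$ is {\it rigid} if there is a sequence $g_n\to\infty$ in $G$ such that $\|\pi_{g_n}\xi-\xi\|\to0$ for all $\xi\in K$. A vector is rigid if it spans a rigid subspace. The representation is {\it mildly mixing} if it has no non-zero rigid vector.
\end{df}

Mild mixing lies strictly between mixing and weak mixing. Our main result is that it gives the exact dividing line.

\begin{theo}\label{main}
Let $-1<q<1$, let $(U_t)$ be any orthogonal representation of $\R$ on a separable real Hilbert space $H_\R$, and let $M$ be the continuous core of $\Gamma_q(H_\R,U_t)''$. Then $M$ is semisolid, and the following are equivalent:
\begin{enumerate}
\item $M$ is solid.
\item $M$ is $\omega$-solid.
\item $M$ is strongly solid.
\item $M$ is stably strongly solid.
\item The representation has no rigid subspace of dimension two.
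\item The representation is the direct sum of a mildly mixing representation and a representation of dimension at most one.
\end{enumerate}
\end{theo}

Condition (5) comes from Raum's work on free Bogoljubov crossed products by $\Z$. Extending \cite{HS11}, he proved their strong solidity for representations which are mixing up to a one-dimensional summand. He also proved that solidity implies (5), and he conjectured that (1), (3) and (5) are equivalent \cite[Theorems 5.2, 5.4 and Conjecture 5.5]{Ra14}. His conjecture is the case $G=\Z$, $q=0$ of our second theorem.

\begin{theo}\label{raum}
Let $-1<q<1$ and let $\pi$ be an orthogonal representation of a countably infinite abelian group $G$ on a separable real Hilbert space $H_\R$. Then conditions $(1)$--$(6)$ are equivalent for $\pi$ and the Bogoljubov crossed product $M=\Gamma_q(H_\R)''\rtimes G$.
\end{theo}

Both theorems rest on Theorem \ref{location}, which holds for every representation. It says that any obstruction to $\omega$-solidity or to stable strong solidity can be conjugated into the part of $M$ built on the rigid vectors. Write $B=L(\R)$ or $B=L(G)$. The proof has three ingredients.
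\begin{enumerate}
\item Non-amenability bounds the length, in the Fock space, of asymptotically commuting unitaries and of normalized amenable subalgebras. This part follows known lines. It combines an Akemann-Ostrand property relative to the length, due in this generality to Isono \cite[Theorem A]{Is26}, with weak compactness \cite{OP10, BHV18}, as in \cite{PV14} and \cite[Section 7]{Is26}.
\item We extend Popa's intertwining and malleability arguments \cite{Po06} from subalgebras to sequences of almost commuting unitaries. Bounded length then gives an intertwiner into $B$ which lies in $M$, and not merely in its ultrapower.
\item The earlier proofs of solidity use that $E_B(xb_ny)\to0$ for $x,y\in\ker E_B$ and every bounded weakly null sequence $(b_n)$ in $B$. This is false without mixing. We replace it by a compactness argument, Lemma \ref{key}, which extracts a rigid vector from an asymptotic commutation relation. This is the main new point.
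\end{enumerate}

The solid factors that we obtain are not isomorphic copies of the known ones. For $q=0$, Theorem \ref{AO} shows that the core has the ${\rm W}^*$-Akemann-Ostrand property exactly when $(U_t)$ is mixing up to a summand of dimension at most one. This has the following consequence.

\begin{theo}\label{cantor}
Let $(U_t)$ be the representation associated with the symmetric Cantor measure (Example $\ref{example}$), and let $N$ be a non-zero finite corner of the core of $\Gamma(H_\R,U_t)''$. Then $N$ is a non-amenable, $\omega$-solid, stably strongly solid ${\rm II_1}$ factor with fundamental group $\R^*_+$. It is not biexact. It does not embed into a free group factor, nor into a finite corner of the core of a free Araki-Woods factor whose representation is mixing up to a summand of dimension at most one.
\end{theo}

Section \ref{prelim} fixes the setting and develops the intertwining criterion. Theorems \ref{main} and \ref{raum} are proved in Section \ref{results}, and Theorem \ref{cantor} in Section \ref{examples}.

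\section{Preliminary background}\label{prelim}

\subsection{The $q$-Araki-Woods algebras and their crossed products}

We refer to \cite{BS91, Sh97, Hi03} for the following facts. Write $U_t=\Lambda^{it}$ on $H_\R\otimes_\R\C$, and let $H$ be the completion of this space for
$$\langle\xi,\eta\rangle_U=\langle 2(1+\Lambda^{-1})^{-1}\xi,\eta\rangle.$$
The $q$-Fock space $\cF(H)=\C\Omega\oplus\bigoplus_{m\geq1}H^{\otimes m}$ has inner product
$$\langle\xi_1\otimes\cdots\otimes\xi_m,\eta_1\otimes\cdots\otimes\eta_m\rangle=\sum_{\gamma\in S_m}q^{\mathrm{inv}(\gamma)}\prod_i\langle\xi_i,\eta_{\gamma(i)}\rangle_U.$$
On each $H^{\otimes m}$, this is equivalent to the usual inner product. Let $P_m$ be the projection onto $H^{\otimes m}$, and put $c^L=\sum_mc^mP_m$ for $|c|\leq1$, with $0^0=1$. A contraction $T$ gives a contraction $\cF(T)=\bigoplus_m T^{\otimes m}$, and $T\mapsto\cF(T)$ is weakly continuous.

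The left and right creation operators $\ell(\xi)$ and $r(\eta)$ are bounded and commute with each other. They are exchanged by the unitary which reverses tensors, and they satisfy
\begin{equation}\label{relations}
\ell(\xi)^*\ell(\eta)-q\,\ell(\eta)\ell(\xi)^*=\langle\eta,\xi\rangle_U,\qquad [\ell(\xi)^*,r(\eta)]=\langle\eta,\xi\rangle_U\,q^L.
\end{equation}
The algebra $\cM=\Gamma_q(H_\R,U_t)''$ is generated by the operators $s(\xi)=\ell(\xi)+\ell(\xi)^*$, $\xi\in H_\R$. The vector $\Omega$ is cyclic and separating, and the vacuum state $\varphi$ has modular group $\Ad\cF(U_{-t})$. The commutant $\cM'$ is generated by the operators $r(\eta)+r(\eta)^*$, where $\eta$ ranges over a real subspace $H_\R'\subset H$ with dense complex span. If $\dim H_\R\geq2$, then $\cM$ is not amenable \cite{No04, KSW23}.

Until the end of Section \ref{results}, we are in one of two situations:
\begin{itemize}
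\item[(I)] $G=\R$ and $\pi_t=U_{-t}$;
\item[(II)] $(U_t)$ is trivial, $G$ is a countably infinite amenable group, and $\pi$ is an orthogonal representation of $G$ on $H_\R$.
\end{itemize}
Let $G$ act on $\cM$ by $\Ad\cF(\pi_g)$, and put $M=\cM\rtimes G$ and $B=L(G)=\{\lambda_g\}''$. The canonical trace $\Tr$ of $M$ is semifinite on $B$ and is preserved by the expectation $E_B(a\lambda_g)=\varphi(a)\lambda_g$. We write $\|\cdot\|_2$ for the norm given by $\Tr$, and $\odot$ for algebraic tensor products. The algebra $\cM$ has the weak$^*$ complete metric approximation property \cite{HRi11, ABW18}. Since $G$ is amenable, so do $M$ and its corners \cite[Section 4]{AD95}.

The map $ab\mapsto a\Omega\otimes b$ identifies $L^2(M)$ with $\cF(H)\otimes L^2(B)$, and $L^2(B)\cong L^2(G)$ as $B$-bimodules. Thus $L^2(M)=L^2(G,\cF(H))$. Here $\cM$ acts pointwise, the Jones projection is $e_B=P_0$, and
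\begin{equation}\label{bimodule}
(\lambda_g\zeta)(h)=\cF(\pi_g)\zeta(g^{-1}h),\qquad(\zeta\lambda_g)(h)=\zeta(hg^{-1}).
\end{equation}
Put $\rho_g\zeta=\zeta\lambda_g$ and $(R(\eta)\zeta)(h)=r(\pi_h\eta)\zeta(h)$. Define
\begin{align*}
M_\ell&=C^*(s(\xi),\lambda_g:\xi\in H_\R,\ g\in G),\\
M_r&=C^*(R(\eta)+R(\eta)^*,\rho_g:\eta\in H_\R',\ g\in G),\\
\cT_\ell&=C^*(\ell(\xi),\lambda_g:\xi\in H,\ g\in G),\\
\cT_r&=C^*(R(\eta),\rho_g:\eta\in H,\ g\in G).
\end{align*}
The algebra $M_\ell\subset\cT_\ell$ is weakly dense in $M$. By the commutation theorem for crossed products \cite[Section X.1]{Ta03}, $M_r\subset\cT_r$ is weakly dense in the algebra $M'$ of right multiplications. The generators of $\cT_\ell$ and their adjoints commute with those of $\cT_r$, with the exception of the relation
\begin{equation}\label{commutator}
[\ell(\xi)^*,R(\eta)]=c_{\xi,\eta}\,q^L,\qquad c_{\xi,\eta}(h)=\langle\pi_h\eta,\xi\rangle_U,
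\end{equation}
and its adjoint.

\begin{lem}\label{nuclear}
The $C^*$-algebras $\cT_\ell$ and $\cT_r$ are nuclear.
\end{lem}

\begin{proof}
Let $K\subset H$ be finite dimensional and put $V=\bigcap_{\xi\in K}\ker\ell(\xi)^*$. By (\ref{relations}), the map $\xi_1\otimes\cdots\otimes\xi_m\otimes v\mapsto\ell(\xi_1)\cdots\ell(\xi_m)v$ is an isometry $\cF(K)\otimes V\to\cF(H)$. It is onto, by induction on the degree. So $C^*(\ell(K))$ acts on $\cF(H)$ by a multiple of its representation on $\cF(K)$. Kuzmin \cite{Ku23} proved that the $C^*$-algebra generated by the creation operators on $\cF(K)$ is isomorphic to the Cuntz-Toeplitz algebra, which is nuclear. Hence the inductive limit $C^*(\ell(H))$ is nuclear. Finally, $\cT_\ell$ and $\cT_r$ are quotients of the crossed product of $C^*(\ell(H))$ by $G$, viewed as a discrete amenable group.
\end{proof}

Call {\it neutral} any product of the operators $\lambda_g$, $\rho_g$, $q^L$ and of multiplications by bounded continuous functions on $G$. Neutral operators commute with $e_B$. Let $\cP$ be the $\ast$-algebra generated by them and by the creation operators $\ell(\xi)$, $R(\eta)$. Moving a neutral operator past a creation or annihilation operator only changes the vector involved. So (\ref{relations}) and (\ref{commutator}) allow {\it Wick ordering}: every word in the generators is a sum of terms $CZA$, where $C$ is a product of creation operators, $Z$ is neutral, and $A$ is a product of annihilation operators. This process does not increase the number of annihilation operators.

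Bounded operators on a Hilbert space act diagonally on its ultrapowers, such as $L^2(M)_\omega$.

\begin{lem}\label{wick}
Let $\zeta\in L^2(M)_\omega$ satisfy $e_Bxy\zeta=0$ for all $x\in M_\ell$ and $y\in M_r$. Then $e_BT\zeta=0$ for all $T\in\cP$.
\end{lem}

\begin{proof}
We have $e_BCZA=0$ unless $C$ is the empty product. So it is enough to show that $e_BA\zeta=0$ when $A$ is a product of $k$ annihilation operators. We use induction on $k$. By linearity and density, we may assume that the factors of $A$ are $\ell(\xi)^*$ with $\xi\in H_\R$ and $R(\eta)^*$ with $\eta\in H_\R'$. Replace each factor $a$ by $a+a^*$. This gives an operator $S\in M_\ell M_r$, so $e_BS\zeta=0$. The difference $S-A$ is a sum of words with fewer than $k$ annihilation operators. Wick ordering and the induction hypothesis give $e_B(S-A)\zeta=0$.
\end{proof}

\subsection{Rigid vectors}

Let $H_\rig\subset H_\R$ be the closed linear span of the rigid vectors of $\pi$. It is invariant, and $\pi$ is mildly mixing on its orthogonal complement. Put
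$$M_\rig=\Gamma_q(H_\rig,U_t)''\rtimes G\subset M.$$
Let $\cF_\rig\subset\cF(H)$ be the Fock space over the closed complex span of $H_\rig$, so that $L^2(M_\rig)=L^2(G,\cF_\rig)$.

\begin{lem}\label{rigid}
The following hold.
\begin{enumerate}
\item Let $\kappa$ be a representation of $G$. If $g_n\to\infty$ and $(\kappa_{g_n}\xi)$ converges in norm, then $\xi$ is rigid.
\item The representation $\cF(\pi)$ is mildly mixing on $\cF(H)\ominus\cF_\rig$.
\item If $G$ is abelian, each of the conditions $(5)$ and $(6)$ of Theorem $\ref{main}$ is equivalent to $\dim H_\rig\leq1$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Choose $m(n)\geq n$ such that $h_n=g_n^{-1}g_{m(n)}\to\infty$. Then $\kappa_{h_n}\xi\to\xi$.

(2) Mild mixing passes to complexifications and direct sums. Our representation is unitarily equivalent to a direct sum of representations $\kappa\otimes\kappa'$ with $\kappa$ mildly mixing. A non-zero rigid vector of $\kappa\otimes\kappa'$ is a Hilbert-Schmidt operator $S\neq0$, and $\|[\kappa_{g_n},SS^*]\|\to0$ for some $g_n\to\infty$. Take $\xi\neq0$ and $c>0$ with $SS^*\xi=c\xi$. Then $\kappa_{g_n}\xi-c^{-1}SS^*\kappa_{g_n}\xi\to0$. As $SS^*$ is compact, a subsequence of $(\kappa_{g_n}\xi)$ converges. By (1), $\xi$ is rigid, which is a contradiction.

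(3) Clearly $\dim H_\rig\leq1$ implies (6), and (6) implies (5). Assume (5), and let $\xi\neq0$ be rigid along $(g_n)$. The subspace $\{\eta:\pi_{g_n}\eta\to\eta\}$ is invariant because $G$ is abelian, and it equals $\R\xi$ by (5). Two independent rigid vectors would therefore span an invariant plane. Such a plane is rigid, by compactness of $O(2)$ and the argument of (1). Hence $\dim H_\rig\leq1$.
\end{proof}

\subsection{Intertwining techniques for sequences of unitaries}

Let $p\in M$ be a non-zero projection of finite trace, and put $N=pMp$.

\begin{df}
A {\it filtration} is a decreasing sequence $\cG=(\cG_k)$ of subsets of $\cU(N)$ such that $p\in\cG_k=\cG_k^*$ and $\cG_{k+1}\cG_{k+1}\subset\cG_k$. A {\it $\cG$-sequence} is a sequence in $\cU(N)$ which eventually lies in each $\cG_k$. We write $\cG\preceq_MB$ if there is no $\cG$-sequence $(u_n)$ such that
\begin{equation}\label{away}
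\|E_B(xu_ny)\|_2\to0,\quad\forall x,y\in M.
\end{equation}
\end{df}

We need two examples. For a von Neumann subalgebra $A\subset N$, we can take $\cG_k=\cU(A)$. Then $\cG\preceq_MB$ is Popa's relation $A\preceq_MB$, in its semifinite form \cite[Lemma 2.2]{HRi11}. For a von Neumann subalgebra $Q\subset N$, we fix a $\|\cdot\|_2$-dense sequence $(y_i)$ in its unit ball and put
$$\cG^Q_k=\{u\in\cU(N):\|[u,y_i]\|_2\leq2^{-k},\ \forall i\leq k\}.$$
The $\cG^Q$-sequences are the sequences of unitaries which asymptotically commute with $Q$.

\begin{lem}\label{average}
Let $\kappa$ be a unitary representation of the abstract group $\cU(N)$. Let $\zeta$ be a vector such that $\inf_{u\in\cG_k}\Re\langle\kappa_u\zeta,\zeta\rangle>0$ for some $k$. Then the closed convex hull of $\kappa(\cG_k)\zeta$ contains a vector $\eta\neq0$ such that $\kappa_{u_n}\eta\to\eta$ for every $\cG$-sequence $(u_n)$.
\end{lem}

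\begin{proof}
Let $\eta_j$ be the element of minimal norm in the closed convex hull $\mathcal C_j$ of $\kappa(\cG_j)\zeta$. For $\xi\in\mathcal C_j$, we have $\|\xi-\eta_j\|^2\leq\|\xi\|^2-\|\eta_j\|^2$. The sets $\mathcal C_j$ decrease, so $(\eta_j)$ converges to some $\eta\in\bigcap_j\mathcal C_j$. The hypothesis gives $\eta\neq0$. If $u\in\cG_{j+1}$, then $\kappa_u\eta\in\kappa_u\mathcal C_{j+1}\subset\mathcal C_j$. Hence $\|\kappa_u\eta-\eta_j\|^2\leq\|\eta\|^2-\|\eta_j\|^2$, which tends to $0$.
\end{proof}

The next proposition adapts the proof of \cite[Theorem 2.1]{Po06}. Note that $v$ does not depend on $n$.

\begin{prop}\label{intertwining}
Assume that $\cG\preceq_MB$. Then there exist $k\geq1$, a non-zero partial isometry $v\in\MM_{1,k}(\C)\otimes pM$ and a normal completely positive contraction $\psi:N\to\MM_k(\C)\otimes B$ such that, for every $\cG$-sequence $(u_n)$,
\begin{equation}\label{inter}
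\|u_nv-v\psi(u_n)\|_2\to0\quad\text{and}\quad\|v^*u_n-\psi(u_n)v^*\|_2\to0.
\end{equation}
\end{prop}

\begin{proof}
We use the following standard inequality in a semifinite algebra. If $X=X^*$ is square integrable, $Y$ is bounded, and $g$ is Lipschitz with $g(0)=0$, then
\begin{equation}\label{lipschitz}
\|[Y,g(X)]\|_2\leq\mathrm{Lip}(g)\,\|[Y,X]\|_2.
\end{equation}
It is clear when $X$ has finite spectrum, and it follows in general by approximation.

The basic construction is $\langle M,e_B\rangle=\BB(\cF(H))\bar\otimes B$, with its canonical trace. For a finite set $F\subset pM$, put $d_F=\sum_{x\in F}xe_Bx^*$. This operator has finite trace, and for $u\in\cU(N)$,
$$\langle ud_Fu^*,d_F\rangle=\sum_{x,y\in F}\|E_B(x^*uy)\|_2^2.$$
For some $F$, this is bounded away from $0$ on some $\cG_j$. Otherwise, using a countable $\|\cdot\|_2$-dense subset of the unit ball of $pM$, we would get a $\cG$-sequence satisfying (\ref{away}).

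Lemma \ref{average} now gives a non-zero, positive, square integrable $d\in p\langle M,e_B\rangle p$ such that $\|[u_n,d]\|_2\to0$ for all $\cG$-sequences. By (\ref{lipschitz}) and approximation, the same holds for $f=1_{[\varepsilon,\infty)}(d)$. This projection has finite trace, and it is non-zero for small $\varepsilon>0$. Cut $f$ by a suitable central projection $1\otimes p_0$, where $p_0\in\mathcal Z(B)$ has finite trace. We may then assume that $f=VV^*$ for a non-zero right $B$-modular partial isometry $V:L^2(Bp_0)^{\oplus k}\to L^2(M)$.

Define $\psi(x)=V^*xV\in\MM_k(\C)\otimes Bp_0$. Let $\zeta$ be the non-zero row with entries $\zeta_j=V(\delta_j\otimes p_0)\in pL^2(M)p_0$. The $j$-th entry of $\zeta\psi(u)$ is $fu\zeta_j$. Therefore
$$\|u_n\zeta-\zeta\psi(u_n)\|_2=\|(1-f)u_nf\|_2\to0.$$
The same holds for the $\cG$-sequence $(u_n^*)$. So $\|[Y_n,X]\|_2\to0$, where
$$Y_n=\begin{pmatrix}u_n&0\\0&\psi(u_n)\end{pmatrix},\qquad X=\begin{pmatrix}0&\zeta\\\zeta^*&0\end{pmatrix}.$$
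The support of $X$ has finite trace, so (\ref{lipschitz}) and approximation give $\|[Y_n,\mathrm{sign}(X)]\|_2\to0$. This is (\ref{inter}) for the polar part $v$ of $\zeta$.
\end{proof}

\section{Structural results for the continuous cores}\label{results}

We keep the notation $N=pMp$, where $p\in M$ is any non-zero projection of finite trace.

\subsection{The deformation and unitaries of bounded length}

Let $(e_i)_{i\geq0}$ be the canonical basis of $\ell^2_\R$. Let $\widetilde M$ be the crossed product built from $H_\R\otimes\ell^2_\R$, $U_t\otimes1$ and $\pi\otimes1$. Each unit vector $e\in\ell^2_\R$ gives a trace-preserving embedding
$$\theta_e:M\to\widetilde M,\qquad\theta_e(s(\xi))=s(\xi\otimes e),\quad\theta_e(\lambda_g)=\lambda_g.$$
The associated isometries $\Theta_e:L^2(M)\to L^2(\widetilde M)$ satisfy
\begin{equation}\label{angle}
\Theta_f^*\Theta_e=\langle e,f\rangle^L.
\end{equation}
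We identify $M$ with $\theta_{e_0}(M)$. Each orthogonal operator $O$ on $\ell^2_\R$ gives a trace-preserving automorphism $\alpha_O$ of $\widetilde M$. It acts on $L^2(\widetilde M)$ as $\cF(1\otimes O)$, and $\alpha_O\theta_e=\theta_{Oe}$.

\begin{theo}\label{length}
Let $\cG$ be a filtration such that $\cG\npreceq_MB$. Then there is a $\cG$-sequence $(u_n)$ such that $\|P_mu_n\|_2\to0$ for every $m$.
\end{theo}

For $\cG_k=\cU(A)$, results of this kind appear in \cite{HRi11} when $q=0$, and in \cite[Theorem B]{Is26} for all $q$ under an assumption on relative commutants. Step (2) below makes such an assumption unnecessary in our setting.

\begin{proof}
Assume that there is no such sequence. For a unit vector $f\in\ell^2_\R$, put
$$I_f=\{w\in\theta_f(p)\widetilde Mp:\|\theta_f(u_n)w-wu_n\|_2\to0\text{ for all $\cG$-sequences }(u_n)\}.$$
Then $D=I_{e_0}$ is a von Neumann subalgebra of $p\widetilde Mp$, and we have $I_f^*I_f\subset D$ and $I_fD\subset I_f$. So the join $z_f$ of the right supports of the elements of $I_f$ lies in the center $\mathcal Z(D)$. If $Oe_0=e_0$, then $\alpha_O(z_f)=z_{Of}$. For $i\geq1$, put $f_i^\pm=(e_0\pm e_i)/\sqrt2$ and $z_i=z_{f_i^+}$.

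{\bf Step (1): $z_1\neq0$.} Let $f=f_1^+$. Let $\cU(N)$ act on $\theta_f(p)L^2(\widetilde M)p$ by $\kappa_u\zeta=\theta_f(u)\zeta u^*$. For $\zeta=\theta_f(p)p$, equation (\ref{angle}) gives
$$\langle\kappa_u\zeta,\zeta\rangle=\langle\theta_f(u),u\rangle=\sum_m2^{-m/2}\|P_mu\|_2^2.$$
By our assumption, this is bounded away from $0$ on some $\cG_k$. The vector given by Lemma \ref{average} lies in the unit ball of $\widetilde M$, so it is a non-zero element of $I_f$.

{\bf Step (2): $z_1\in M$.} Let $M_i\subset\widetilde M$ be the crossed product built from $H_\R\otimes(\R e_0+\R e_i)$. The projection $z_i$ is fixed by $\alpha_O$ whenever $O$ fixes $e_0$ and $e_i$. Letting such operators $O$ tend weakly to the projection onto $\R e_0+\R e_i$, we get $z_i\in M_i$. Next, $z_i$ is the image of $z_1$ under the transposition of $e_1$ and $e_i$. It follows that $z=E_M(z_i)$ does not depend on $i$ and that $z_i\to z$ weakly. In particular $z\in\mathcal Z(D)$. So the self-adjoint elements $y_i=z_i-z\in M_i\ominus M$ commute with each other.

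Say that a vector of $H\otimes e_j$ has colour $j$. Let $X_{12}$ be the closed span of the elementary tensors with letters of colours $0,1,2$ in which colour $2$ occurs, and in which no letter of colour $1$ stands to the right of a letter of colour $2$. This space is invariant under $G$, and under the left creation and annihilation operators of colours $0$ and $1$. So $L^2(G,X_{12})$ is a left $M_1$-module. It contains $y_2$, hence also $y_1y_2$. Exchanging the colours $1$ and $2$, we get $y_2y_1\in L^2(G,X_{21})$.

The spaces $X_{12}$ and $X_{21}$ are graded, and no pattern of colours occurs in both. In each degree they are therefore orthogonal for the undeformed inner product, which is equivalent to the deformed one. Thus $X_{12}\cap X_{21}=0$, and $y_1y_2=y_2y_1=0$. By symmetry, $y_iy_j=0$ for all $i\neq j$. So $\sum_iy_i^2\leq p$. All the $y_i$ have the same $\|\cdot\|_2$-norm, so they vanish.

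{\bf Step (3): Doubling the angle.} By Step (2), $z_1$ is fixed by the reflection $e_1\mapsto-e_1$. Write $f=f_1^+$ and $e=f_1^-$. Then $z_e=z_f\neq0$, so there exist $w_+\in I_f$ and $w_-\in I_e$ with $w=w_+w_-^*\neq0$. Take a $\cG$-sequence $(u_n)$ satisfying (\ref{away}). We have $\|\theta_f(u_n)w-w\theta_e(u_n)\|_2\to0$, and hence
$$\|w\|_2^2=\lim_n\langle w\theta_e(u_n)w^*,\theta_f(u_n)\rangle.$$
To reach a contradiction, we show that
\begin{equation}\label{orthogonal}
\lim_{n\to\omega}\langle a\theta_e(u_n)b,\theta_f(u_n)\rangle=0,\quad\forall a,b\in\widetilde M.
\end{equation}
Since $p$ has finite trace, Kaplansky's theorem reduces this to the case where $\zeta\mapsto a\zeta b$ lies in the algebra $\cP$ associated with $\widetilde M$. So consider a Wick ordered term $CZA$. Annihilation operators and neutral operators preserve the range of $\Theta_e$ and of $\Theta_f$. More precisely, $ZA\Theta_e=\Theta_eT$ and $\Theta_f^*C=C'\Theta_f^*$ for some $T,C'$ in the algebra $\cP$ of $M$. As $e\perp f$, equation (\ref{angle}) gives $\Theta_f^*CZA\Theta_e=C'e_BT$. By (\ref{away}) and Lemma \ref{wick}, $\lim_\omega\|e_BTu_n\|_2=0$. This proves (\ref{orthogonal}).
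\end{proof}

\subsection{Semisolidity of the continuous core}

\begin{theo}\label{relative}
Let $Q\subset N$ be a von Neumann subalgebra with no amenable direct summand.
\begin{enumerate}
\item We have $\cG^Q\preceq_MB$. In particular, $Q'\cap N\preceq_MB$.
\item If $Q=\sN_N(A)''$ for an amenable subalgebra $A\subset N$, then $A\preceq_MB$.
\end{enumerate}
\end{theo}

\begin{cor}\label{semisolid}
If $G$ is abelian, then $M$ is semisolid.
\end{cor}

We need two lemmas. Let $\cK$ be a Hilbert space, and let $\cH$ be an ultrapower of $L^2(M)\otimes\cK$ along any ultrafilter. The algebra $M\odot M'\odot\BB(\cK)$ acts on $\cH$. Call $\xi\in\cH$ {\it normal} if its vector functional is normal on $M$ and on $M'$. Let $\Pi_\infty$ be the projection of $\cH$ onto $\bigcap_m\ker P_m$. The first lemma is a version of \cite[Theorem A]{Is26}. We derive it from Lemma \ref{nuclear} by the arguments of \cite{Oz04, Sh04}.

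\begin{lem}\label{min}
Let $\Pi$ be a projection on $\cH$ commuting with $M_\ell\odot M_r\odot\BB(\cK)$. Assume that the representation of this algebra on $\Pi\cH$ is continuous for the minimal norm. Then for every normal $\xi\in\cH$,
$$|\langle X\xi,\Pi\xi\rangle|\leq\|\Pi\xi\|^2\,\|X\|_{\min},\quad\forall X\in M\odot M'\odot\BB(\cK).$$
The projection $\Pi_\infty$ satisfies these assumptions.
\end{lem}

\begin{proof}
The inequality holds on $M_\ell\odot M_r\odot\BB(\cK)$ by assumption. Since $\xi$ is normal, $\langle(xy\otimes T)\xi,\Pi\xi\rangle$ is separately normal in $x\in M$ and in $y\in M'$. The algebra $M_\ell$ is contained in a nuclear $C^*$-algebra, so it is locally reflexive \cite[Chapter 9]{BO08}. Hence, for every finite dimensional $E\subset M$, the inclusion of $E$ is a pointwise ultraweak limit of complete contractions $E\to M_\ell$. This extends the inequality to $M\odot M_r\odot\BB(\cK)$. The same argument then applies to the second leg.

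The space $\Pi_\infty\cH$ is invariant under $\cT_\ell$, $\cT_r$ and $\BB(\cK)$, and $q^L$ vanishes on it. By (\ref{commutator}), these three algebras commute on $\Pi_\infty\cH$. The first two are nuclear, so the product representation is continuous for the minimal norm.
\end{proof}

\begin{lem}\label{amenable}
Let $\xi=p\xi\in\cH$ be normal, with $\Pi_\infty\xi\neq0$. Let $Q\subset N$ be generated by elements $x$ for which there is a bounded sequence $(w_k)$ in $M'\odot\BB(\cK)$ with $w_k\xi\to x\xi$ and $w_k^*\xi\to x^*\xi$. Then $Q$ has a non-zero amenable direct summand.
\end{lem}

\begin{proof}
By Lemma \ref{min}, the functional $X\mapsto\|\Pi_\infty\xi\|^{-2}\langle X\xi,\Pi_\infty\xi\rangle$ is unital and contractive. It extends to a state $\Psi$ on $\BB(L^2(M))\otimes_{\min}M'\otimes_{\min}\BB(\cK)$. For $x$ and $w_k$ as in the statement, $X_k=x-w_k$ satisfies $\Psi(X_k^*X_k)\to0$ and $\Psi(X_kX_k^*)\to0$. An operator $T$ in the first leg commutes with $w_k$, so
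$$\Psi(xT-Tx)=\Psi(X_kT-TX_k)\to0.$$
Thus the restriction of $\Psi$ to $\BB(L^2(M))$ is central for the $\ast$-algebra generated by these elements $x$. It is normal on $M$, and $\Psi(p)=1$. By the Cauchy-Schwarz inequality and Kaplansky's theorem, it is $Q$-central. Let $z\in\mathcal Z(Q)$ be the support of the normal trace $\Psi|_Q$. Then $Qz$ has a hypertrace extending a faithful normal trace, so it is amenable \cite{Co76}.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{relative}$]
(1) Suppose that $\cG^Q\npreceq_MB$, and take $(u_n)$ as in Theorem \ref{length}. The vector $\xi=(u_n)\in L^2(M)_\omega$ is normal, satisfies $\Pi_\infty\xi=\xi\neq0$, and commutes with $Q$. This contradicts Lemma \ref{amenable}, applied with $\cK=\C$. The second assertion follows because $\cU(Q'\cap N)\subset\cG^Q_k$ for all $k$.

(2) Put $\cK=L^2(N^\op)$. The algebra $N$ has the complete metric approximation property and $A$ is amenable, so the weak compactness theorem \cite[Proposition 3.6]{BHV18} applies. After rescaling, it gives a net of positive vectors $\xi_i\in L^2(A\bar\otimes A^\op)\subset L^2(M)\otimes\cK$ with the following properties:
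\begin{itemize}
\item $\|(a\otimes1)\xi_i-(1\otimes a^\op)\xi_i\|\to0$ for all $a\in A$.
\item $\langle(x\otimes1)\xi_i,\xi_i\rangle\to\Tr(x)$ for all $x\in N$.
\item For each $v$ in a set of partial isometries generating $Q$, there are contractions $T_k\in N\odot N^\op$ such that
\begin{align*}
\lim_k\limsup_i\|(v\otimes1)\xi_i-(1\otimes v^\op)\xi_iT_k\|&=0,\\
\lim_k\limsup_i\|(v^*\otimes1)\xi_i-(1\otimes v^\op)^*\xi_iT_k^*\|&=0.
\end{align*}
\end{itemize}
Let $\xi=(\xi_i)$ in the ultrapower along a cofinal ultrafilter. It is normal, by the second property and because $\xi_i=\xi_i^*$. The maps $\zeta\mapsto(1\otimes v^\op)\zeta T_k$ are contractions in $M'\odot\BB(\cK)$. So the third property and Lemma \ref{amenable} force $\Pi_\infty\xi=0$, that is, $\xi=\sum_mP_m\xi$.

By (\ref{angle}), there is a unit vector $f$ with $0<\langle f,e_0\rangle<1$ and $\|\Theta_f\xi-\xi\|\leq\frac14\|p\|_2$. For $a\in\cU(A)$ we have $a\xi=(1\otimes a^\op)\xi$, so the same estimate holds with $a\xi$ in place of $\xi$. Since $\Theta_f(a\xi)=\theta_f(a)\Theta_f\xi$, we obtain
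$$\|\theta_f(a)p-a\|_2=\|(\theta_f(a)-a)\xi\|\leq\tfrac12\|p\|_2.$$
The equality is the second property, applied to $pE_M(|\theta_f(a)-a|^2)p$. Consequently,
$$\sum_m\langle f,e_0\rangle^m\|P_ma\|_2^2=\langle\theta_f(a)p,a\rangle\geq\tfrac12\|p\|_2^2,\quad\forall a\in\cU(A).$$
Theorem \ref{length} now gives $A\preceq_MB$.
\end{proof}

\begin{proof}[Proof of Corollary $\ref{semisolid}$]
Let $A\subset N$ be of type ${\rm II_1}$, and suppose that $Q=A'\cap N$ is not amenable. Choose a non-zero projection $z\in\mathcal Z(Q)$ such that $Qz$ has no amenable direct summand. Theorem \ref{relative}, applied in $zMz$, gives $Az\preceq_MB$. This is impossible, since $Az$ is of type ${\rm II_1}$ and $B$ is abelian.
\end{proof}

\subsection{Solidity of the continuous core and mild mixing}

The next theorem makes no assumption on the representation.

\begin{theo}\label{location}
Let $Q\subset N$ be a von Neumann subalgebra with no amenable direct summand. Assume that one of the following holds:
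\begin{itemize}
\item[(a)] $Q'\cap N^\omega$ is diffuse;
\item[(b)] $Q=\sN_N(A)''$ for a diffuse amenable subalgebra $A\subset N$.
\end{itemize}
Then there exist $k\geq1$ and a non-zero partial isometry $v\in\MM_{1,k}(\C)\otimes pM$ such that $v^*Qv\subset\MM_k(\C)\otimes M_\rig$.
\end{theo}

\begin{cor}\label{solid}
If $\dim H_\rig\leq1$, then $M$ is $\omega$-solid and stably strongly solid. In particular, this holds for every mildly mixing representation of a countably infinite amenable group.
\end{cor}

If $\kappa$ is a unitary representation of $G$ on a separable Hilbert space $\cK$, we make $L^2(G,\cK)$ a $B$-bimodule by (\ref{bimodule}), with $\kappa$ in place of $\cF(\pi)$. For $G=\R$, call $p'\in B$ an {\it interval projection} if its Fourier transform is the indicator function of a bounded interval. For every compact $C\subset\R$, the operator $1_Cp'$ on $L^2(\R)$ is then Hilbert-Schmidt.

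\begin{lem}\label{key}
Assume that $\kappa$ is mildly mixing. For $1\leq i\leq k$, let $\xi_i,\eta_i\in L^2(G,\cK)$, and let $(b_{n,i})_n$ and $(c_{n,i})_n$ be bounded sequences in $B$ with $b_{n,i}\to0$ weakly. If
$$\Big\|\sum_ib_{n,i}\xi_i-\sum_i\eta_ic_{n,i}\Big\|\to0,$$
then $\|\sum_ib_{n,i}\xi_i\|\to0$.
\end{lem}

\begin{proof}
Put $\zeta_n=\sum_ib_{n,i}\xi_i$. If the conclusion fails, we may assume that $\|\zeta_n\|^2\geq2\delta>0$ for all $n$. Define the unitary $W$ by $(W\zeta)(h)=\kappa_h^{-1}\zeta(h)$. It carries the left action of $b\in B$ to $1\otimes b$ on $\cK\otimes L^2(G)$. Put
$$\zeta_n'=W\zeta_n=\sum_i(1\otimes b_{n,i})W\xi_i.$$

{\bf Step (1): Both sequences are tight in $\cK$.} Let $(E_l)_{l\geq1}$ be finite rank projections on $\cK$ increasing to $1$. They commute with $1\otimes B$, so $\sup_n\|(1-E_l)\zeta_n'\|\to0$ as $l\to\infty$. They also commute with the right action of $B$, and $\zeta_n$ differs from $\sum_i\eta_ic_{n,i}$ by a norm null sequence. So $\sup_n\|(1-E_l)\zeta_n\|\to0$ as well. After passing to a subsequence of $(E_l)$, the function $\Phi(x)=\sum_l\|(1-E_l)x\|^2$ on $\cK$ satisfies
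\begin{equation}\label{tight}
\int_G\big(\Phi(\zeta_n(h))+\Phi(\zeta_n'(h))\big)\,dh\leq\delta,\quad\forall n.
\end{equation}
The set $S=\{x\in\cK:\|x\|=1,\ \Phi(x)\leq1\}$ is closed, and $\|(1-E_l)x\|^2\leq1/l$ on $S$. Hence $S$ is compact in norm.

{\bf Step (2): The mass leaves every compact set $C\subset G$.} Let $(b_n)$ be bounded and weakly null in $B$, and let $f\in L^2(G)$. Then $\|1_Cb_nf\|\to0$. This is clear for discrete $G$. For $G=\R$, we may assume by density that $f=p'f$ for an interval projection $p'$, and then $1_Cb_nf=(1_Cp')b_nf\to0$ by compactness. By density again, $\|1_C\zeta_n\|=\|1_C\zeta_n'\|\to0$.

{\bf Step (3): Finding a rigid vector.} Fix a compact set $C\subset G$. For large $n$, we have $\int_{G\setminus C}\|\zeta_n(h)\|^2\,dh>\delta$. By (\ref{tight}), there is $h\notin C$ such that
$$\Phi(\zeta_n(h))+\Phi(\zeta_n'(h))<\|\zeta_n(h)\|^2=\|\zeta_n'(h)\|^2.$$
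For $x=\zeta_n'(h)/\|\zeta_n'(h)\|$, both $x$ and $\kappa_hx$ lie in $S$. As $C$ is arbitrary, we get $h_j\to\infty$ and $x_j\in S$ with $\kappa_{h_j}x_j\in S$. Along a subsequence, $x_j\to x\in S$ and $(\kappa_{h_j}x_j)$ converges. Then $(\kappa_{h_j}x)$ converges too. By Lemma \ref{rigid}(1), the unit vector $x$ is rigid, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem $\ref{location}$]
Take $\cG=\cG^Q$ in case (a), and $\cG_j=\cU(A)$ for all $j$ in case (b). By Theorem \ref{relative}, $\cG\preceq_MB$. Let $v$ and $\psi$ be given by Proposition \ref{intertwining}.

Suppose that $y\in N$ admits two $\cG$-sequences $(u_n)$ and $(u_n')$ such that
\begin{equation}\label{good}
u_n\to0\text{ weakly}\quad\text{and}\quad\|u_ny-yu_n'\|_2\to0.
\end{equation}
We claim that $v^*yv\in\MM_k(\C)\otimes M_\rig$. Put $b_n=\psi(u_n)$ and $c_n=\psi(u_n')$. Since $\psi$ is normal, $b_n\to0$ weakly. By (\ref{inter}),
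$$\|b_n(v^*yv)-(v^*yv)c_n\|_2\to0\quad\text{and}\quad\|b_n^*b_n(v^*yv)-v^*yv\|_2\to0.$$
Let $\xi$ be the matrix obtained by projecting the entries of $v^*yv$ onto
$$L^2(M)\ominus L^2(M_\rig)=L^2(G,\cF(H)\ominus\cF_\rig).$$
This projection is $B$-bimodular, so $b_n\xi-\xi c_n\to0$ and $b_n^*b_n\xi\to\xi$. By Lemma \ref{rigid}(2), Lemma \ref{key} applies to each entry of the first relation. It gives $b_n\xi\to0$. The second relation then gives $\xi=0$, which proves the claim.

In case (a), take a weakly null sequence of unitaries in $Q'\cap N^\omega$. Since $N$ has separable predual, a diagonal argument gives a weakly null $\cG^Q$-sequence $(u_n)$. Every $y\in Q$ satisfies (\ref{good}) with $u_n'=u_n$.

In case (b), let $y\in\sN_N(A)$ be a partial isometry. Then $yy^*$ and $y^*y$ lie in $A$. As $A$ is diffuse, there is a weakly null sequence $(u_n)$ in $\cU(A)$ commuting with $yy^*$. The element $u_n'=y^*u_ny+p-y^*y$ is a unitary of $A$, and $u_ny=yu_n'$. So $y$ satisfies (\ref{good}). By polar decomposition, these partial isometries have the same linear span as $\sN_N(A)$, and this span is a weakly dense $\ast$-subalgebra of $Q$ (see \cite[Section 3]{BHV18}).
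\end{proof}

\begin{proof}[Proof of Corollary $\ref{solid}$]
Here $M_\rig$ is the crossed product of an abelian algebra by $G$, so it is amenable. Suppose that a non-amenable $Q\subset N$ satisfies (a) or (b). Choose a non-zero projection $z\in\mathcal Z(Q)$ such that $Qz$ has no amenable direct summand. In case (a), $(Qz)'\cap(zNz)^\omega$ is diffuse. In case (b), $\sN_{zNz}(Az)''$ contains $Qz$ as a unital subalgebra, so it has no amenable direct summand either. Replacing $p$ by $z$, we may thus assume that $Q$ has no amenable direct summand.

Take $v$ as in Theorem \ref{location}, and let $Q_1\subset N$ be generated by $Q$ and $vv^*$. Then $v^*Q_1v\subset\MM_k(\C)\otimes M_\rig$. So $vv^*Q_1vv^*$ embeds into a finite corner of an amenable algebra, and it is amenable. Therefore $Q_1$ has a non-zero amenable direct summand, and so does its unital subalgebra $Q$. This is a contradiction.
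\end{proof}

\begin{proof}[Proof of Theorems $\ref{main}$ and $\ref{raum}$]
Now $G$ is abelian. Semisolidity is Corollary \ref{semisolid}. By Lemma \ref{rigid}(3) and Corollary \ref{solid}, conditions (5) and (6) are equivalent, and they imply (2) and (4). The implications $(4)\Rightarrow(3)\Rightarrow(1)$ and $(2)\Rightarrow(1)$ are immediate.

It remains to prove $(1)\Rightarrow(5)$, which for $G=\Z$ and $q=0$ is \cite[Theorem 5.4]{Ra14}. Suppose that $K=\{\xi\in H_\R:\pi_{g_n}\xi\to\xi\}$ has dimension at least two, for some $g_n\to\infty$. This subspace is closed and invariant, and $\Gamma_q(K,U_t)''$ is not amenable. Hence $M_K=\Gamma_q(K,U_t)''\rtimes G$ is not amenable (in case (I), by Takesaki duality). Choose a projection $p\in B$ of finite trace such that $P=pM_Kp$ is not amenable. On $L^2(M_K)$, the map $\Ad\lambda_{g_n}$ acts as $\cF(\pi_{g_n})\otimes1$, which tends strongly to $1$. So $(\lambda_{g_n}p)$ is a weakly null central sequence of unitaries in $P$.

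Let $z\in\mathcal Z(P)$ be a non-zero projection such that $Pz$ has no amenable direct summand. If $\mathcal Z(P)z$ is diffuse, then $Pz$ is not solid. Otherwise we can shrink $z$ so that $Pz$ is a non-amenable ${\rm II_1}$ factor with property Gamma. Such a factor is not solid, by \cite[Proposition 7]{Oz04}. In both cases $zMz$ is not solid. In case (II), $M$ itself is then not solid, because solidity passes to corners of diffuse finite algebras.
\end{proof}

\section{New examples of solid ${\rm II_1}$ factors}\label{examples}

In this section, $q=0$ and $M$ is the continuous core of $\Gamma(H_\R,U_t)''$.

\subsection{Mixing and the Akemann-Ostrand property}

We say that a tracial von Neumann algebra $(N,\tau)$ has {\it property} $({\rm W^*AO})$ if, for every bounded sequence $(x_n)$ in $N$ which is weakly null along $\omega$, the functional
$$a\otimes b^\op\mapsto\lim_{n\to\omega}\tau(x_n^*ax_nb)$$
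on $N\odot N^\op$ is continuous for the minimal norm. Equivalently, $L^2(N^\omega)\ominus L^2(N)$ is weakly contained in the coarse bimodule. This property clearly passes to von Neumann subalgebras. Free group factors have it \cite{Oz10}, and so do all biexact tracial algebras \cite[Section 7]{DP23}.

\begin{theo}\label{AO}
All corners of $M$ of finite trace have property $({\rm W^*AO})$ if and only if $(U_t)$ is the direct sum of a mixing representation and a representation of dimension at most one.
\end{theo}

The sufficiency of mixing is in the spirit of the results on relative biexactness in \cite{DP23, KY26}. For the necessity, we use the kind of norm estimate that appears in \cite{BCKW23} for $q$-Gaussian algebras.

\begin{proof}
$\Longleftarrow$ Let $\cH=L^2(M)_\omega$, and let $\mathcal E$ be the space of all $\zeta\in e_B\cH$ such that $1_C\zeta=0$ for every compact $C\subset\R$. Consider the closed subspaces
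$$\cH_1=(M_\ell M_re_B\cH)^\perp,\qquad\cH_2=\overline{\mathrm{span}}\,M_\ell M_r\mathcal E,\qquad\cH_3=\overline{\mathrm{span}}\bigcup_CM_\ell M_r1_Ce_B\cH.$$
The algebras $M_\ell$ and $M_r$ preserve the space of vectors killed by all the $1_C$. So $\cH_2\perp\cH_3$ and $\cH=\cH_1\oplus\cH_2\oplus\cH_3$.

By Lemma \ref{wick}, $\cH_1$ is invariant under $\cP$, and $q^L=e_B$ vanishes on it. So the nuclear algebras $\cT_\ell$ and $\cT_r$ commute on $\cH_1$. Hence $M_\ell\odot M_r$ acts on $\cH_1$ continuously for the minimal norm.

Let $K$ be the summand of dimension at most one. The representation is trivial on $K$, so $M_K=\Gamma(K)''\bar\otimes L(\R)$ is abelian. Let $P$ be the projection onto $L^2(M_K)$. We claim that
\begin{equation}\label{compress}
\langle xy\zeta,\zeta\rangle=\langle(PxP)(PyP)\zeta,\zeta\rangle,\quad\forall x\in M_\ell,\ y\in M_r,\ \zeta\in\mathcal E.
\end{equation}
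The operators $\lambda_t$ and $\rho_t$ preserve $\mathcal E$ and commute with $P$. So we may take $x\in\cM$, and $y$ of the form $h\mapsto\cF(\pi_h)b\cF(\pi_h)^*$ with $b\in\cM'$. Then $e_Bx(1-P)ye_B$ is multiplication by the function
$$h\mapsto\langle\cF(\pi_h)(1-P)b\Omega,x^*\Omega\rangle.$$
By mixing, this function vanishes at infinity, so it kills $\mathcal E$. This proves (\ref{compress}). The algebra $PMP=M_KP$ is abelian and commutes with $PM'P$. So the right-hand side of (\ref{compress}) is continuous for the minimal norm, and therefore so is the action of $M_\ell\odot M_r$ on $\cH_2$.

Now let $p\in M$ have finite trace, and let $(x_n)$ be a sequence of contractions in $pMp$ which is weakly null along $\omega$. For $a,b\in M$ and an interval projection $p'$,
$$\|1_CE_B(ax_nb)\|_2\leq\|1_Cp'E_B(ax_nb)\|_2+\|(1-p')ap\|_2\,\|b\|.$$
The first term tends to $0$ along $\omega$, because $1_Cp'$ is compact. The second is small when $p'$ is large. So the normal vector $\xi=(x_n)$ is orthogonal to $\cH_3$. We conclude by Lemma \ref{min}, applied to the projection onto $\cH_1\oplus\cH_2$.

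$\Longrightarrow$ Suppose first that there is a rigid subspace of dimension two. The proof of Theorem \ref{main} gives a non-amenable algebra $pM_Kp$ with a weakly null central sequence of unitaries. By $({\rm W^*AO})$, the functional $a\otimes b^\op\mapsto\Tr(ab)$ on this algebra is continuous for the minimal norm. This implies amenability \cite{Co76}, a contradiction. So $\dim H_\rig\leq1$, and it remains to show that $(U_t)$ is mixing on $H_1=H_\R\ominus H_\rig$.

Let $|t_n|\to\infty$, and assume that $U_{t_n}|_{H_1}\to T$ weakly. We must show that $T=0$. Fix a projection $p\in B$ of finite trace. Let $S$ be the positive operator on $H_1$ given by $\langle S\xi,\xi\rangle=\|ps(T\xi)p\|_2^2$. It commutes with $(U_t)$, because $T$ does and $\lambda_t$ commutes with $p$.

Let $\xi_1,\dots,\xi_m\in H_1$ be orthonormal. Put $a_i=ps(\xi_i)p$ and $b_i=ps(T\xi_i)p$. The sequence $x_n=\lambda_{t_n}p$ is weakly null, and $x_n^*a_ix_n=ps(U_{t_n}\xi_i)p\to b_i$ weakly. So $({\rm W^*AO})$ gives
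$$\sum_i\langle S\xi_i,\xi_i\rangle\leq\Tr(p)\,\Big\|\sum_ia_i\otimes b_i^\op\Big\|_{\min}\leq2\Tr(p)\,\Big\|\sum_i\ell(\xi_i)\otimes b_i^\op\Big\|_{\min}.$$
We have $\ell(\xi_i)^*\ell(\xi_j)=\langle\xi_j,\xi_i\rangle_U$, and this Gram matrix has norm at most $2$. Also $\|b_i\|\leq2$. So the last norm is at most $\sqrt{8m}$. Since this bound is $o(m)$ for all orthonormal families, $S$ is compact. A mildly mixing representation has no non-zero finite dimensional invariant subspace, so $S=0$. Letting $p$ increase to $1$, we get $T=0$.
\end{proof}

By Theorems \ref{main} and \ref{AO}, the isomorphism class of $\Gamma(H_\R,U_t)''$ remembers whether $(U_t)$ is mildly mixing, and whether it is mixing, in each case up to a summand of dimension at most one.

\subsection{The Cantor measure}

\begin{exam}\label{example}
Let $(\varepsilon_n)_{n\geq1}$ be independent uniform signs, and let $\mu$ be the law of $\sum_n\varepsilon_n3^{-n}$. Put
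$$H_\R=\{f\in L^2(\R,\mu):f(-x)=\overline{f(x)}\},\qquad(U_tf)(x)=e^{itx}f(x).$$
This classical representation is mildly mixing but not mixing. We recall why.

We have $\langle U_t1,1\rangle=\prod_{n\geq1}\cos(3^{-n}t)$. At $t=2\pi3^k$, this equals $\prod_{n\geq1}\cos(2\pi3^{-n})\neq0$ for every $k\geq0$. So $(U_t)$ is not mixing.

For large $|t|$, choose $n(t)$ such that $3^{-n(t)}|t|\in[\pi/4,3\pi/4)$. Let $g$ depend only on $\varepsilon_1,\dots,\varepsilon_m$. If $n(t)>m$, integrating over $\varepsilon_{n(t)}$ gives
$$\Big|\int e^{itx}g\,d\mu\Big|\leq|\cos(3^{-n(t)}t)|\,\|g\|_1\leq2^{-1/2}\|g\|_1.$$
Such functions are dense in $L^1(\mu)$. Hence $\limsup_{|t|\to\infty}|\langle U_tf,f\rangle|\leq2^{-1/2}\|f\|^2$ for all $f$, and $(U_t)$ is mildly mixing.
\end{exam}

\begin{proof}[Proof of Theorem $\ref{cantor}$]
The representation of Example \ref{example} is neither trivial nor periodic, so $\Gamma(H_\R,U_t)''$ is a non-amenable factor of type ${\rm III_1}$ \cite{Sh97}. Its core $M$ is a non-amenable ${\rm II_\infty}$ factor with a trace-scaling flow. So all non-zero finite corners of $M$ are isomorphic to $N$, and $N$ has fundamental group $\R_+^*$. By Theorem \ref{main}, $N$ is $\omega$-solid and stably strongly solid.

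The representation is not mixing and has no invariant line. By Theorem \ref{AO}, $N$ does not have property $({\rm W^*AO})$. So $N$ is not biexact, and it does not embed into any ${\rm II_1}$ factor with property $({\rm W^*AO})$. These include the free group factors and, by Theorem \ref{AO} again, the finite corners of the cores in the statement.
\end{proof}

\end{document}
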